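# Gaussian primes with one coordinate in a sparse set

Claude

*Autonomous unpublished manuscript*

## 1. Heuristics and statement of results

For each positive integer $b$ the polynomial $a^2+b^2$ should be prime for infinitely many $a$. This is not known for any single $b$. One therefore lets $b$ run over a set $\mathcal B\subset[1,Y]$ and asks how small this set may be.

Fouvry and Iwaniec [FoI] obtained the asymptotic formula whenever the density of $\mathcal B$ exceeds a negative power of $\log Y$. Much thinner sets have been treated by exploiting their special structure. These include the squares [FI1], the squares of primes [HL], the integers missing three decimal digits [P] and, with lower bounds in place of asymptotics, the values of $y^2+1$ and $y^3+z^3$ [M1].

For general sets the first power saving is due to Merikoski [M2]. He proved the asymptotic formula for $|\mathcal B|\geqslant Y^{4/5+\varepsilon}$, provided that $\mathcal B$ does not concentrate on the multiples of a large integer. Without this proviso he obtained a lower bound for $|\mathcal B|\geqslant Y^{1-\delta}$, with a small unspecified $\delta$. In this paper we lower the exponent $4/5$ to $5/8$.

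Throughout we put $Y=\sqrt X$ and $L=\log X$. The congruence $a^2+b^2\equiv0\pmod p$ has one solution if $p\mid 2b$, and $1+\chi_4(p)$ solutions otherwise. The expected density of primes is thus governed by

$$\mathfrak S(b)=\prod_{p\nmid 2b}\Big(1-\frac{\chi_4(p)}{p-1}\Big),$$

which satisfies $(\log L)^{-1}\ll\mathfrak S(b)\ll\log L$ for $1\leqslant b\leqslant Y$. Accordingly we write

$$\sum_{\substack{a\in\mathbb Z\\ a^2+b^2\leqslant X}}\Lambda(a^2+b^2)=2\,\mathfrak S(b)\sqrt{X-b^2}+E(X;b).\tag{1.1}$$

Trivially $E(X;b)\ll YL$.

Fix positive constants $\varepsilon,\delta,C$. Let $\mathcal B$ be a set of integers and $H$ a number with

$$\mathcal B\subset[YL^{-C},Y],\qquad |\mathcal B|\leqslant H,\qquad H\geqslant Y^{5/8+\varepsilon}.\tag{1.2}$$

We assume that two elements of $\mathcal B$ seldom have a large common factor, in the sense that

$$\sum_{b,b'\in\mathcal B}(b,b')^{\delta}\leqslant H^2L^{C}.\tag{G}$$

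THEOREM 1. *If* (1.2) *and* (G) *hold, then for every $A>0$*

$$\sum_{b\in\mathcal B}|E(X;b)|\ll HYL^{-A}.\tag{1.3}$$

*The implied constant is ineffective and depends only on $\varepsilon,\delta,C,A$.*

Taking $H=|\mathcal B|$ gives the asymptotic formula for primes $a^2+b^2\leqslant X$ with $b\in\mathcal B$. Here are three consequences.

COROLLARY 1. *Let $\varepsilon,A>0$. We have $|E(X;\ell)|\leqslant YL^{-A}$ for all but $O(Y^{5/8+\varepsilon})$ primes $\ell\in[YL^{-A},Y]$. If a set of primes has at least $y^{5/8+\varepsilon}$ elements up to $y$ for arbitrarily large $y$, then there are infinitely many primes $a^2+\ell^2$ with $\ell$ in this set.*

The corresponding exponent in [M2] is $4/5$. We may now take for $\ell$, for instance, the primes $y^3+2z^3$ of Heath-Brown [HB].

COROLLARY 2. *With $a$ running over all integers and $y,z$ over positive integers, we have for every $A>0$*

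$$\sum_{a^2+(y^3+z^3)^2\leqslant X}\Lambda\big(a^2+(y^3+z^3)^2\big)=2\sum_{y^3+z^3\leqslant Y}\mathfrak S(y^3+z^3)\sqrt{X-(y^3+z^3)^2}+O(X^{5/6}L^{-A}).$$

This replaces the lower bound of [M1] for this polynomial by an asymptotic formula.

COROLLARY 3. *Fix a base $q\geqslant3$ and a set of $q^\sigma$ digits with $\sigma>5/8$. Let $\mathcal C$ be the set of positive integers written with these digits only. For every $A>0$,*

$$\sum_{\substack{a^2+b^2\leqslant X\\ b\in\mathcal C}}\Lambda(a^2+b^2)=2\sum_{\substack{b\leqslant Y\\ b\in\mathcal C}}\mathfrak S(b)\sqrt{X-b^2}+O(Y^{1+\sigma}L^{-A}).$$

Since $\log2/\log3=0.6309\dots$, this includes the integers whose ternary digits are all $0$ or $2$. In base ten any five digits suffice, where [P] requires seven.

*Remarks.* Hypothesis (G) serves the same purpose as the proviso in [M2], and is somewhat more restrictive. Both hold automatically for sets of primes of the required size. When $\mathcal B$ consists of multiples of a large integer, one meets possible zeros of Hecke $L$-functions of large conductor, including those of characters of infinite order. We prove nothing for such sets, so the lower bound of [M2] for completely arbitrary sets is not superseded. Nor do we reach the exponent $1/2$ of the squares.

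Let us indicate where $5/8$ comes from. The congruence sums are treated as in [FoI]. The parity problem is overcome by a bilinear form whose inner variable, of size $N$, carries the Möbius function, as in [FoI] and [FI2]. Following [FI1], Cauchy's inequality leads to a congruence $b_2\equiv\rho b_1$ modulo a determinant $\Delta$ of size $N$. Merikoski detects this congruence by characters and separates them according to conductor. He estimates the large conductors in mean square, which is useful only for conductors below $H$. His treatment of the small moduli $f$ requires $N>f^3$.

We improve both ranges. For $f>Y/H$ we apply Cauchy's inequality again, in $\Delta$ and $\rho$, as Heath-Brown and Li [HL] did for squares of primes. This produces fourth moments of character sums over $\mathcal B$. The large sieve handles conductors between $Y^2/H^2$ and $H^2$, and Huxley's large values theorem handles those between $Y/H$ and $H^2/\sqrt Y$. These ranges overlap when $H>Y^{5/8}$. For the small moduli we use a two-dimensional large sieve, which needs only $N>f^2$.

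## 2. Preliminary reductions

We may assume that $X$ is large and that $\varepsilon,\delta\leqslant1/10$. The symbol $Y^{o(1)}$ stands for a factor which is $O_\eta(Y^\eta)$ for every $\eta>0$. Let $H_d$ be the number of multiples of $d$ in $\mathcal B$. The divisor bound and (G) give

$$\sum_dH_d\ll HY^{o(1)},\qquad \sum_dd^{\delta/2}H_d^2\ll H^2L^C.\tag{2.1}$$

Gothic letters denote nonzero ideals of $\mathbb Z[i]$, and $\|\mathfrak m\|$ is the norm. We write $\mu$ and $\tilde\Lambda$ for the Möbius and von Mangoldt functions on ideals, and we apply them to elements through the ideals these generate. An element or ideal is *primitive* if no rational prime divides it. We identify $\mathbb C$ with $\mathbb R^2$ and denote the scalar product by a dot.

Choose $\lambda(b)=\pm1$ on $\mathcal B$ so that $\lambda(b)E(X;b)=|E(X;b)|$, and put $\lambda(b)=0$ elsewhere. Let $\kappa=L^{-2A-2}$. By enlarging $C$ we may assume that $\kappa\geqslant L^{-C}$. Take a smooth function $\phi:\mathbb R\to[0,1]$ with

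$$\phi(t)=1\ \ (t\leqslant1-\kappa),\qquad \phi(t)=0\ \ (t\geqslant1),\qquad \phi^{(j)}\ll_jL^{Cj}.\tag{2.2}$$

Put

$$\omega(u)=\lambda(\operatorname{Im}u)\,\phi(|u|^2/X),\qquad I_j(b)=\int_{\mathbb R}\phi\Big(\frac{t^2+b^2}X\Big)\log^j(t^2+b^2)\,dt .$$

For given $b$, the $t$ with $(1-\kappa)X\leqslant t^2+b^2\leqslant X$ fill at most two intervals of length $O(\sqrt\kappa\,Y)$. So smoothing either side of (1.1) costs $O(YL^{-A})$.

Next, $\Lambda(a^2+b^2)=\tilde\Lambda(a+ib)$ unless $a^2+b^2=p^k$ with $k\geqslant2$. For given $b$ there are $O(\tau(b^2))$ such $a$ with $k=2$, and $O(Y^{2/3}L)$ with $k\geqslant3$. Hence it suffices to prove that

$$\sum_{u\in\mathbb Z[i]}\tilde\Lambda(u)\omega(u)=\sum_b\lambda(b)\mathfrak S(b)I_0(b)+O(HYL^{-A}).\tag{2.3}$$

## 3. A combinatorial identity

Let $U=Y^{4/5}$, and let subscripts indicate truncation by the norm. On ideals of norm exceeding $U$ we have Vaughan's identity

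$$\tilde\Lambda=\mu_{\leqslant U}*\log\|\cdot\|-\mu_{\leqslant U}*\tilde\Lambda_{\leqslant U}*1+\mu_{>U}*\gamma,\qquad\gamma=\tilde\Lambda_{>U}*1 .$$

Here $0\leqslant\gamma(\mathfrak m)\leqslant\log\|\mathfrak m\|$, and $\gamma(\mathfrak m)=0$ if $\|\mathfrak m\|\leqslant U$. The identity applies on the support of $\omega$. Introduce the congruence sums

$$\mathcal A_j(\mathfrak d)=\sum_{u\in\mathfrak d}\omega(u)\log^j|u|^2\qquad(j=0,1).$$

The left side of (2.3) equals $T_1-T_2+S$, where

$$T_1=\sum_{\|\mathfrak m\|\leqslant U}\mu(\mathfrak m)\big(\mathcal A_1(\mathfrak m)-\mathcal A_0(\mathfrak m)\log\|\mathfrak m\|\big),$$

$$T_2=\sum_{\|\mathfrak c\|,\|\mathfrak m\|\leqslant U}\tilde\Lambda(\mathfrak c)\mu(\mathfrak m)\mathcal A_0(\mathfrak{cm}),$$

$$S=\frac14\sum_{w}\gamma(\bar w)\sum_{|z|^2>U}\mu(z)\,\omega(\bar wz).\tag{3.1}$$

In (3.1) the variables run over nonzero Gaussian integers, and only $|z|^2<Y^{6/5}$ contributes.

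## 4. The congruence sums

Every ideal is uniquely of the form $\mathfrak d=k\,(n,\nu+i)$, where $k,n\geqslant1$ and $\nu$ is a root of $\nu^2+1\equiv0\pmod n$. Its norm is $k^2n$. We have $a+ib\in\mathfrak d$ exactly when $k\mid b$ and $a\equiv\nu b\pmod{kn}$. Put $g_b(\mathfrak d)=1/kn$ if $k\mid b$, and $g_b(\mathfrak d)=0$ otherwise, and write

$$\mathcal A_j(\mathfrak d)=\sum_b\lambda(b)g_b(\mathfrak d)I_j(b)+r_j(\mathfrak d).\tag{4.1}$$

We use the large sieve inequality of Fouvry and Iwaniec [FoI]:

$$\sum_{Q<n\leqslant2Q}\ \sum_{\nu^2+1\equiv0\,(n)}\Big|\sum_{|m|\leqslant Z}c_m\,e\Big(\frac{m\nu}n\Big)\Big|^2\ll(Q+Z)\sum_m|c_m|^2.\tag{4.2}$$

LEMMA 1. *For $1\leqslant D\leqslant X$ and $j=0,1$ we have*

$$\sum_{\|\mathfrak d\|\leqslant D}|r_j(\mathfrak d)|\ll(DHY)^{1/2}Y^{o(1)}.$$

*Proof.* Let $F_b(t)$ be the integrand in $I_j(b)$. It is supported on $|t|\leqslant Y$, and $F_b^{(m)}\ll Y^{-m+o(1)}$. By Poisson summation,

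$$r_j(\mathfrak d)=\frac1{kn}\sum_{h\ne0}\sum_{b}\lambda(kb)\,\hat F_{kb}\Big(\frac h{kn}\Big)e\Big(\frac{hb\nu}n\Big).$$

Fix $k$, a range $Q<n\leqslant2Q$, and $\eta>0$. The terms with $|h|>J=kQY^{\eta-1}$ are negligible.

Let $W(t)$ be the truncated double sum with $n$ replaced by a real variable $t$ inside $\hat F_{kb}$ only. Then

$$|W(n)|\leqslant|W(Q)|+\int_Q^{2Q}|W'(t)|\,dt.$$

Both $\hat F_b(\xi)$ and $\xi\hat F_b'(\xi)$ are $O(Y^{1+o(1)})$. Collecting terms by $m=hb$, we see that $W(t)$ and $tW'(t)$ have the form $\sum c_me(m\nu/n)$, where the $c_m$ do not depend on $n,\nu$ and

$$|m|\leqslant QY^\eta,\qquad\sum|c_m|^2\ll JHY^{2+o(1)}.$$

There are $O(Q)$ pairs $(n,\nu)$. By Cauchy's inequality and (4.2), the range in question contributes

$$\ll(kQ)^{-1}Q^{1/2}\big(QY^\eta\cdot JHY^{2+o(1)}\big)^{1/2}=(QHY/k)^{1/2}Y^{\eta+o(1)}.$$

Sum this over dyadic $Q\leqslant D/k^2$ and then over $k$. □

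For $D=U^2$ the bound of Lemma 1 is $O(HY^{1-1/80})$. Thus the remainders $r_j$ make an acceptable contribution to $T_1$ and $T_2$.

## 5. Evaluation of $T_1$ and $T_2$

In this section $c$ denotes a positive absolute constant, not always the same.

LEMMA 2. *Let $1\leqslant b\leqslant Y$ and $U^{1/2}\leqslant Z\leqslant U$, and let $q$ be $1$ or a rational prime. Then*

$$\sum_{\substack{\|\mathfrak m\|\leqslant Z\\(\mathfrak m,q)=1}}\mu(\mathfrak m)g_b(\mathfrak m)\ll e^{-c\sqrt L},\tag{5.1}$$

$$-\sum_{\|\mathfrak m\|\leqslant U}\mu(\mathfrak m)g_b(\mathfrak m)\log\|\mathfrak m\|=\mathfrak S(b)+O(e^{-c\sqrt L}).\tag{5.2}$$

*Proof.* The function $g_b$ is multiplicative on ideals of coprime norms. Attach a formal variable to each prime ideal, and let $\mathbf 1_{p\mid b}$ indicate that $p\mid b$. The local factors of $\mu g_b$ at a split prime, at an inert prime and at $2$ are respectively

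$$1-\frac{x+y}p+\mathbf 1_{p\mid b}\frac{xy}p,\qquad1-\mathbf 1_{p\mid b}\frac xp,\qquad1-\frac x2.\tag{5.3}$$

Write the summand of (5.1), including the coprimality condition, as the convolution of $\mu(\mathfrak m)/\|\mathfrak m\|$ with a function $h$. By (5.3), the Euler factors of $\sum|h(\mathfrak d)|\,\|\mathfrak d\|^{1/\sqrt L}$ are $1+O(p^{-2+2/\sqrt L})$ for $p\nmid bq$, and $1+O(p^{-1+2/\sqrt L})$ otherwise. Since $bq$ has $O(L)$ prime factors, this series is $O(L)$. In particular the ideals with $\|\mathfrak d\|>Z^{1/2}$ contribute $O(e^{-c\sqrt L})$ to $\sum|h(\mathfrak d)|$.

For the remaining $\mathfrak d$ we use the prime ideal theorem in the forms

$$\sum_{\|\mathfrak m\|\leqslant t}\frac{\mu(\mathfrak m)}{\|\mathfrak m\|}\ll e^{-c\sqrt{\log t}},\qquad-\sum_{\|\mathfrak m\|\leqslant t}\frac{\mu(\mathfrak m)}{\|\mathfrak m\|}\log\|\mathfrak m\|=\frac4\pi+O(e^{-c\sqrt{\log t}}).$$

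These give (5.1), and they give (5.2) with main term $\frac4\pi\sum h(\mathfrak d)$, where $q=1$. Setting $x=y=1$ in (5.3) shows that $\sum h(\mathfrak d)=L(1,\chi_4)\mathfrak S(b)=\frac\pi4\mathfrak S(b)$. □

By (4.1) and Lemmas 1 and 2,

$$T_1=\sum_b\lambda(b)\mathfrak S(b)I_0(b)+O(HYe^{-c\sqrt L}).\tag{5.4}$$

In $T_2$ the ideal $\mathfrak c=\mathfrak p^j$ is a power of a prime ideal above a rational prime $p$. Write $\mathfrak m=\mathfrak m_0\mathfrak m_1$ with $\mathfrak m_0\mid p$ and $(\mathfrak m_1,p)=1$. There are at most four choices of $\mathfrak m_0$, and

$$g_b(\mathfrak{cm})=g_b(\mathfrak{cm}_0)g_b(\mathfrak m_1),\qquad g_b(\mathfrak{cm}_0)\leqslant g_b(\mathfrak c),\qquad\sum_{\|\mathfrak c\|\leqslant U}\tilde\Lambda(\mathfrak c)g_b(\mathfrak c)\ll L .$$

If $\mathfrak m_0=(1)$ or $p\leqslant U^{1/4}$, we apply (5.1) to the sum over $\mathfrak m_1$. In the remaining case $g_b(\mathfrak{cm}_0)\leqslant p^{-j-1}+\mathbf 1_{p\mid b}\,p^{-j}$, and the sum over $\mathfrak m_1$ is trivially $O(L^3)$. So this case contributes $O(U^{-1/4}L^4)$ to the coefficient of $\lambda(b)I_0(b)$. Therefore

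$$T_2\ll HYe^{-c\sqrt L}.\tag{5.5}$$

## 6. Reduction of $S$ to a mean square

We shall prove the following estimate in Sections 7–9.

PROPOSITION 1. *Assume* (1.2), (G) *and* (2.2), *and let $Y^{3/4}\leqslant N\leqslant Y^{5/4}$. Let $\beta(z)$ be real, bounded by $1$, and supported on primitive $z$ with $N<|z|^2\leqslant2N$. Suppose that for every $A'>0$*

$$\sum_z\beta(z)\,e\Big(\Big(\frac yh+\frac\xi{\sqrt N}\Big)\cdot z\Big)\ll_{A'}h^2(1+|\xi|)^2NL^{-A'}\tag{S}$$

*for all $h\geqslant1$, $y\in\mathbb Z^2$ and $\xi\in\mathbb R^2$. Then for every $A>0$*

$$\Omega=\sum_w\Big|\sum_z\beta(z)\omega(\bar wz)\Big|^2\ll NH^2L^{-A}.\tag{6.1}$$

Here $A$ is arbitrary and need not be the exponent used to define $\kappa$. We now deduce that

$$S\ll HYL^{-A}\quad\text{for every }A>0.\tag{6.2}$$

In (3.1) replace $z$ by $kz$, with $k\geqslant1$ and $z$ primitive. The terms with $k>Y^{1/100}$ contribute

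$$\ll Y^{o(1)}\sum_{k>Y^{1/100}}H_kY/k\ll HY^{99/100+o(1)}.$$

For smaller $k$ we have $\mu(kz)=\mu(k)\mu(z)\mathbf 1_{(z,k)=1}$, where $\mu(k)$ is the Möbius function of the ideal $(k)$. The function $\omega(ku)$ has the same form as $\omega(u)$, with $Y/k$ in place of $Y$ and $\{b:kb\in\mathcal B\}$ in place of $\mathcal B$. This set satisfies (1.2) and (G) with the same $H$, and with $2C$ in place of $C$. Moreover

$$(Y/k)^{3/4}\leqslant U/k^2<|z|^2<(Y/k)^{6/5}.$$

Split this range into $O(L)$ intervals $N<|z|^2\leqslant N'$ with $N'\leqslant2N$. In each of them $w$ takes $O(X/k^2N)$ values. By Cauchy's inequality and (6.1), each interval contributes $O(k^{-1}HYL^{1-A/2})$. Summation over the intervals and over $k$ gives (6.2).

It remains to check (S) for the coefficients just used. The Siegel–Walfisz theorem for $\mathbb Z[i]$ (see [FI1, §16] and [IK, Chapter 5]) states that the sum of $\mu(z)$ over $|z|^2\leqslant Z$, restricted to any residue class and any sector, is $O_{A'}(Z(\log Z)^{-A'})$. Splitting into classes modulo $h$ and summing by parts in $|z|$ and $\arg z$ gives (S) for $\mu$ itself on any annulus $N<|z|^2\leqslant N'$.

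Now write the restriction of $\mu$ to primitive ideals coprime to $k$ as $\mu*\alpha$. Comparing Euler factors shows that $|\alpha|\leqslant1$. It also shows that if $\alpha(\mathfrak d)\neq0$, then every rational prime dividing $\|\mathfrak d\|$ divides $k$ or divides $\mathfrak d$. Hence

$$\sum|\alpha(\mathfrak d)|\,\|\mathfrak d\|^{-1}\ll L,\qquad\sum|\alpha(\mathfrak d)|\,\|\mathfrak d\|^{-3/4}\ll Y^{o(1)}.$$

The terms with $\|\mathfrak d\|>\sqrt N$ contribute $O(N^{7/8}Y^{o(1)})$ to (S). For each other $\mathfrak d=(d)$ we apply the bound for $\mu$ with $N/|d|^2$, $\bar dy$ and $\bar d\xi/|d|$ in place of $N$, $y$ and $\xi$. This proves (S).

Since (5.4), (5.5) and (6.2) give (2.3), Theorem 1 is reduced to Proposition 1.

## 7. Transformation of $\Omega$

Put $[w,z]=\operatorname{Im}\bar wz$. On expanding the square in (6.1) we obtain variables $w,z_1,z_2$. We write

$$\Delta=[z_1,z_2],\qquad b_j=[w,z_j],$$

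so that $|\Delta|\leqslant2N$ and

$$\Delta w=b_2z_1-b_1z_2.\tag{7.1}$$

If $\Delta=0$ then $z_2=\pm z_1$. These terms contribute $O(HY^{1+o(1)})$, which is acceptable because $NH\geqslant Y^{11/8}$.

Let $\Delta\ne0$. Since $z_1,z_2$ are primitive, there is a unique reduced rational residue class $\rho$ modulo $\Delta$ with $z_2\equiv\rho z_1\pmod\Delta$. By (7.1), the Gaussian integers $w$ correspond bijectively to the pairs of integers $b_1,b_2$ with

$$b_2\equiv\rho b_1\pmod\Delta.\tag{7.2}$$

Write $z_j=x_j+iy_j$. The vectors $(x_1,x_2)$ and $(y_1,y_2)$ are linearly independent and lie in the lattice

$$\Gamma(\Delta,\rho)=\{(s,t)\in\mathbb Z^2:t\equiv\rho s\pmod\Delta\},$$

which has covolume $|\Delta|$.

LEMMA 3. *Let $M\geqslant1$. Suppose that a convex set, symmetric about the origin and of area at most $M|\Delta|$, contains two independent vectors of $\Gamma(\Delta,\rho)$. Then it contains $O(M)$ points of this lattice.*

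*Proof.* Apply Pick's formula to the convex hull of these lattice points. □

Put $\theta=L^{-A-3C}$. Applying Lemma 3 to the square $|s|,|t|\leqslant\sqrt{2N}$ gives

$$\#\{(z_1,z_2)\text{ with given }\Delta\text{ and }\rho\}\ll\theta^{-2}\qquad\text{if }|\Delta|\geqslant\theta N.\tag{7.3}$$

We next dispose of the terms with $0<|\Delta|\leqslant2\theta N$. Fix $b_1,b_2$ and $\Delta$. At most $(b_1,b_2,\Delta)$ classes $\rho$ satisfy (7.2). Since $|w|\leqslant Y/\sqrt N$, equation (7.1) places both of our vectors in the region

$$|s|,|t|\leqslant\sqrt{2N},\qquad|b_2s-b_1t|\leqslant|\Delta|Y/\sqrt N .$$

Its area is $O(|\Delta|L^C)$, because $b_1\geqslant YL^{-C}$. Hence each $\rho$ arises from $O(L^{2C})$ pairs $z_1,z_2$. By (2.1), these terms contribute in absolute value

$$\ll L^{2C}\sum_{b_1,b_2\in\mathcal B}\ \sum_{0<|\Delta|\leqslant2\theta N}(b_1,b_2,\Delta)\ll\theta NL^{2C}\sum_dH_d^2\ll NH^2L^{-A}.$$

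We may therefore insert a factor $\psi(\Delta/\theta N)$, where $\psi:\mathbb R\to[0,1]$ is a fixed smooth function which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Call the resulting sum $\Omega^*$. We detect (7.2) by Ramanujan sums, using

$$\mathbf 1_{\Delta\mid m}=|\Delta|^{-1}\sum_{f\mid\Delta}c_f(m).$$

This gives

$$\Omega^*=\frac1N\sum_{z_1,z_2}\beta(z_1)\beta(z_2)\sum_{f\mid\Delta}\sum_{b_1,b_2}\lambda(b_1)\lambda(b_2)\,c_f(b_2-\rho b_1)\,\Phi\Big(\frac{z_1}{\sqrt N},\frac{z_2}{\sqrt N},\frac{b_1}Y,\frac{b_2}Y\Big),$$

where, with $t=[u_1,u_2]$,

$$\Phi(u_1,u_2,v_1,v_2)=\frac{\psi(t/\theta)}{|t|}\prod_{j=1}^2\phi\Big(\frac{|u_j|^2\,|v_2u_1-v_1u_2|^2}{t^2}\Big).$$

Multiply $\Phi$ by a fixed smooth compactly supported function equal to $1$ for $|u_j|\leqslant2$, $|v_j|\leqslant1$. Each derivative of the product is bounded by a power of $L$. Hence its Fourier transform on $\mathbb R^6$ satisfies

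$$\int|\hat\Phi(\xi)|(1+|\xi|)^4\,d\xi\ll L^{C_1},\tag{7.4}$$

with $C_1$ depending only on $A$ and $C$.

For $\xi=(\xi_1,\xi_2,t_1,t_2)$ put

$$\beta_j(z)=\beta(z)e(\xi_j\cdot z/\sqrt N),\qquad\lambda_j(b)=\lambda(b)e(t_jb/Y),$$

$$K_f(\rho)=\sum_{b_1,b_2}\lambda_1(b_1)\lambda_2(b_2)\,c_f(b_2-\rho b_1).$$

We split the moduli $f$ at

$$F=Y^{3/8-\varepsilon/2}.$$

Fourier inversion yields

$$\Omega^*=\frac1N\int\hat\Phi(\xi)\big(\Omega_1(\xi)+\Omega_2(\xi)\big)\,d\xi,\tag{7.5}$$

where

$$\Omega_1=\sum_{f\leqslant F}\ \sum_{\substack{z_1,z_2\\ f\mid\Delta}}\beta_1(z_1)\beta_2(z_2)K_f(\rho),\qquad\Omega_2=\sum_{f>F}\ \sum_{\substack{z_1,z_2\\ f\mid\Delta,\ |\Delta|\geqslant\theta N}}\beta_1(z_1)\beta_2(z_2)K_f(\rho).$$

In $\Omega_1$ we have included the pairs $z_2=\pm z_1$, with $\rho=\pm1$. This inclusion and the restriction in $\Omega_2$ are both legitimate, since $\Phi$ vanishes when $|\Delta|\leqslant\theta N$.

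Finally we compute the multiplicative Fourier transform of $K_f$. A star on a sum over residues restricts it to reduced classes. For a character $\chi$ modulo $f$, opening the Ramanujan sum gives

$$\sideset{}{^*}\sum_{\rho\,(f)}K_f(\rho)\chi(\rho)=\chi(-1)G_1(\chi)G_2(\bar\chi),\qquad G_j(\chi)=\sum_b\lambda_j(b)\sideset{}{^*}\sum_{a\,(f)}\chi(a)e\Big(\frac{ab}f\Big).\tag{7.6}$$

Suppose that $\chi$ is induced by the primitive character $\chi^*$ modulo $r$. Removing the condition $(a,f/r)=1$ by Möbius inversion, we find that the last inner sum equals

$$\mathfrak g(\chi^*)\sum_{\substack{dm=f/r\\ d\mid b}}d\,\mu(m)\chi^*(m)\overline{\chi^*}(b/d).$$

Here $\mathfrak g(\chi^*)$ is the Gauss sum and $\mu$ is the rational Möbius function. Consequently

$$|G_j(\chi)|\leqslant\sqrt r\sum_{d\mid f/r}d\,\big|S_j(\overline{\chi^*};d)\big|,\qquad S_j(\chi;d)=\sum_b\lambda_j(db)\chi(b).\tag{7.7}$$

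Note that $|S_j(\chi;d)|\leqslant H_d$.

## 8. Estimation of $\Omega_1$

Put $\hat\beta_j(x)=\sum_z\beta_j(z)e(x\cdot z)$. Let $\mathcal Y_h$ be the set of elements of exact order $h$ in $(\mathbb Z/h\mathbb Z)^2$, and put

$$P(h)=\sum_{j=1}^2\sum_{y\in\mathcal Y_h}|\hat\beta_j(y/h)|^2.$$

LEMMA 4. *We have $P(h)\ll N^2$ for $h\leqslant F$. Moreover, for every $A'>0$,*

$$\sum_{h\leqslant F}\frac{P(h)}h\ll(1+|\xi|)^4N^2L^{-A'}.\tag{8.1}$$

*Proof.* We have $F\leqslant\sqrt N\,Y^{-\varepsilon/2}$. So for $h\leqslant F$ each class modulo $h$ contains $O(N/h^2)$ points of the support of $\beta$. The first assertion follows by Parseval's identity.

Let $Q\leqslant F$, and consider the points $y/h$ of $\mathbb R^2/\mathbb Z^2$ with $Q<h\leqslant2Q$ and $y\in\mathcal Y_h$. Fix one of them. If $y'/h'$ is within $N^{-1/2}$ of it, then for suitable representatives the vector $v=hy'-h'y$ has length at most $R=4Q^2/\sqrt N$.

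This vector lies in $\mathbb Zy+h\mathbb Z^2$, a sublattice of $\mathbb Z^2$ of index $h$. Since $R\ll h$, there are $O(1+R+R^2/h)=O(1+R)$ possibilities for $v$. As $y$ has order $h$, the vector $v$ determines $h'$ modulo $h$. It therefore determines $h'$, and then $y'$.

Our points thus fall into $O(1+R)$ sets, each of which is $N^{-1/2}$-spaced. The two-dimensional large sieve [Hu1] bounds the sum of $|\hat\beta_j|^2$ over one such set by $O(N\sum|\beta(z)|^2)=O(N^2)$. Hence

$$\sum_{Q<h\leqslant2Q}\frac{P(h)}h\ll N^2\Big(\frac1Q+\frac Q{\sqrt N}\Big).$$

This suffices for $h>L^{A'}$. For smaller $h$ we use (S) with the exponent $4A'$. □

For primitive $z_1,z_2$ we have $f\mid\Delta$ exactly when $z_2\equiv\rho z_1\pmod f$ for some reduced class $\rho$, which is then unique. Detecting this congruence by additive characters, we obtain

$$\Omega_1=\sum_{f\leqslant F}\frac1{f^2}\sum_{h\mid f}\ \sum_{y\in\mathcal Y_h}\hat\beta_2(y/h)\sideset{}{^*}\sum_{\rho\,(f)}K_f(\rho)\,\hat\beta_1(-\rho y/h).$$

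The group $(\mathbb Z/f\mathbb Z)^*$ acts on $\mathcal Y_h$ through $(\mathbb Z/h\mathbb Z)^*$. So the functions on $\mathcal Y_h$ decompose orthogonally according to the characters $\chi$ of conductor dividing $h$. On each component the sum over $\rho$ acts as multiplication by the number (7.6). Therefore

$$|\Omega_1|\leqslant\sum_{f\leqslant F}\frac1{f^2}\sum_{h\mid f}P(h)\max_{\operatorname{cond}\chi\,\mid\, h}|G_1(\chi)G_2(\bar\chi)|.$$

For $\chi$ of conductor $r$, (7.7) and Cauchy's inequality give

$$f^{-2}|G_1(\chi)G_2(\bar\chi)|\leqslant\sum_{dm=f/r}\frac{\tau(dm)H_d^2}{rm^2}.$$

Replace the maximum by a sum over $r\mid h$, and write $h=rs$ with $s\mid dm$. We arrive at

$$|\Omega_1|\leqslant\sum_{d,m}\frac{\tau(dm)H_d^2}{m^2}\sum_{s\mid dm}\ \sum_{r\leqslant F/s}\frac{P(rs)}r.\tag{8.2}$$

Let $Z\geqslant1$. For $dm>Z$ we use $P(rs)\ll N^2$ and $\tau(dm)^2\ll Z^{-\delta/4}(dm)^{\delta/2}$. By (2.1), these terms contribute $O(N^2H^2L^{C+1}Z^{-\delta/4})$.

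For $dm\leqslant Z$ we write $1/r=s/h$ and use (8.1). These terms contribute $O(Z^3(1+|\xi|)^4N^2H^2L^{-A'})$.

Choose $Z$ to be a large power of $L$, and then choose $A'$ larger still. We conclude that for every $A''>0$

$$\Omega_1\ll(1+|\xi|)^4N^2H^2L^{-A''}.\tag{8.3}$$

## 9. Estimation of $\Omega_2$

We need two standard results on a sum $S(\chi)=\sum_{b\leqslant Z}c_b\chi(b)$ with $\sum|c_b|^2\leqslant G$. A star on a sum over characters restricts it to primitive ones. The first result is the large sieve inequality [IK, Theorem 7.13],

$$\sum_{r\leqslant R}\ \sideset{}{^*}\sum_{\chi\,(r)}|S(\chi)|^2\ll(Z+R^2)G.\tag{9.1}$$

The second is Huxley's large values theorem ([Hu2]; see [IK, Theorem 9.18]). It states that the number $n(V)$ of primitive characters of modulus at most $R$ with $|S(\chi)|\geqslant V$ satisfies

$$n(V)\ll_\eta(RZ)^\eta\big(ZGV^{-2}+R^2ZG^3V^{-6}\big)\tag{9.2}$$

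for every $\eta>0$.

LEMMA 5. *Let $1\leqslant Z\leqslant Y$ and $1\leqslant R\ll Y^{5/4}$. Suppose that $|c_b|\leqslant1$ and that exactly $G$ of the $c_b$ are nonzero. Then*

$$\frac1R\sum_{r\leqslant R}\ \sideset{}{^*}\sum_{\chi\,(r)}|S(\chi)|^4\ll\Big(\frac{ZG^3}R+Y^{5/4}G^2\Big)Y^{o(1)}.$$

*Proof.* We may assume that $G\geqslant1$. If $R\geqslant Y^{3/4}$, apply (9.1) to $S(\chi)^2$. By the divisor bound the left side is

$$\ll(R+Y^2/R)\,G^2Y^{o(1)}\ll Y^{5/4+o(1)}G^2 .$$

Now let $R<Y^{3/4}$. The characters with $|S(\chi)|\leqslant1$ contribute $O(R)$, and always $|S(\chi)|\leqslant G$. For $1\leqslant V\leqslant G$, (9.1) and (9.2) together give

$$n(V)V^4\ll\Big(ZGV^2+R^2\min\big(GV^2,\ ZG^3V^{-2}\big)\Big)Y^{o(1)}\leqslant\big(ZG^3+R^2Z^{1/2}G^2\big)Y^{o(1)}.$$

Here we bounded the minimum by the geometric mean. Sum over dyadic $V$ and note that $RZ^{1/2}\leqslant Y^{5/4}$. □

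Given $f$ and a reduced class $\rho$ modulo $f$, there are $O(N/f)$ multiples $\Delta$ of $f$ to consider. For each of them there are $O(N/f)$ lifts of $\rho$ modulo $\Delta$. By (7.3),

$$\Omega_2\ll\theta^{-2}N^2\sum_{F<f\leqslant2N}\frac1{f^2}\sideset{}{^*}\sum_{\rho\,(f)}|K_f(\rho)|.$$

By Cauchy's inequality, Parseval's identity, (7.6) and (7.7), the inner sum is at most

$$\Big(\sum_{\chi\,(f)}|G_1(\chi)G_2(\bar\chi)|^2\Big)^{1/2}\ll Y^{o(1)}\sum_{j=1}^2\ \sum_{rdm=f}rd^2\Big(\sideset{}{^*}\sum_{\chi\,(r)}|S_j(\chi;d)|^4\Big)^{1/2}.$$

Hence

$$\Omega_2\ll N^2Y^{o(1)}\sum_{j=1}^2\ \sum_{F<rdm\leqslant2N}\frac1{rm^2}\Big(\sideset{}{^*}\sum_{\chi\,(r)}|S_j(\chi;d)|^4\Big)^{1/2}.$$

Fix $d$ and $m$, and split the sum over $r$ into ranges $R/2<r\leqslant R$, where $F/dm<R\ll N$. Apply Cauchy's inequality in $r$, and then Lemma 5 with $Z=Y/d$ and $G=H_d$. Since $Z/R\leqslant Ym/F$, we obtain

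$$\Omega_2\ll N^2Y^{o(1)}\sum_{d,m}m^{-3/2}\Big((Y/F)^{1/2}H_d^{3/2}+Y^{5/8}H_d\Big).$$

Now $H_d\leqslant H$ and $\sum H_d\ll HY^{o(1)}$. Also $Y/F\leqslant HY^{-\varepsilon/2}$ and $Y^{5/8}\leqslant HY^{-\varepsilon}$. It follows that

$$\Omega_2\ll N^2H^2Y^{-\varepsilon/5},\tag{9.3}$$

uniformly in $\xi$.

Insert (8.3), with $A''=A+C_1$, and (9.3) into (7.5), and use (7.4). This gives $\Omega^*\ll NH^2L^{-A}$. Proposition 1 is proved, and with it Theorem 1.

## 10. Three special sets

*Proof of Corollary 1.* Let $\mathcal B$ be the set of exceptional primes, and suppose that $H=|\mathcal B|\geqslant Y^{5/8+\varepsilon}$. Then (G) holds with $\delta=1/2$, since its left side is at most $H^2+H\sqrt Y$. For large $X$, Theorem 1 with $A+1$ in place of $A$ contradicts the definition of $\mathcal B$.

For the second assertion, a dyadic subdivision gives arbitrarily large $Y$ such that the given set has at least $Y^{5/8+\varepsilon/2}$ elements in $(Y/4,Y/2]$. By the first assertion, with $\varepsilon/4$ in place of $\varepsilon$, one of these primes $\ell$ is not exceptional. For it the sum (1.1) is $\gg Y$, while the proper prime powers contribute $O(Y^{2/3}L^2)$. □

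In the other two proofs we verify (G) through the inequality

$$\sum_{b,b'\in\mathcal B}(b,b')^\delta\leqslant\sum_dd^\delta H_d^2.\tag{10.1}$$

*Proof of Corollary 2.* Put $Z=Y^{1/3}$. Let $\mathcal B$ consist of the sums of two positive cubes in $[YL^{-C},Y]$, with $C$ large in terms of $A$. The pairs $y,z$ with $y^3+z^3<YL^{-C}$ make an acceptable contribution by the trivial bound for $E(X;b)$.

Each $b\leqslant Y$ has $Y^{o(1)}$ representations as a sum of two positive cubes. By Hooley [Ho], only $O(Y^{5/9+o(1)})$ of them have more than two, and these also make an acceptable contribution. It follows too that $H=|\mathcal B|\asymp Z^2$. So it remains only to check (G).

The congruence $y^3+z^3\equiv0\pmod{p^k}$ has $O(kp^{4k/3})$ solutions, as one sees by sorting them according to the power of $p$ dividing $(y,z)$. Hence

$$H_d\ll Z^2d^{-2/3+o(1)}\qquad(d\leqslant Z).$$

Any $d>Z$ has either a divisor in $(\sqrt Z,Z]$ or a prime factor exceeding $Z$. In the first case $H_d\ll Z^{5/3+o(1)}$, and in the second $H_d\leqslant3Z$. Take $\delta=1/10$ and use the first bound in (2.1), which does not depend on (G). The right side of (10.1) is then

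$$\ll Z^4\sum_{d\leqslant Z}d^{1/10-4/3+o(1)}+Z^{3/10+5/3+2+o(1)}\ll H^2 .\qquad\square$$

*Proof of Corollary 3.* The set $\mathcal C$ has $O(y^\sigma)$ elements up to $y$. So the elements below $YL^{-C}$ make an acceptable contribution when $C$ is large. Let $\mathcal B=\mathcal C\cap[YL^{-C},Y]$ and $H=|\mathcal B|\asymp Y^\sigma$.

Suppose that $q^j\leqslant d<q^{j+1}$ and $d\leqslant Y$. A multiple of $d$ is determined by what remains after its last $j$ digits are deleted. Therefore $H_d\ll(Y/d)^\sigma$. Since $2\sigma>5/4$, the right side of (10.1) is $O(H^2)$ for $\delta=1/10$, and Theorem 1 applies. □

## References

[FoI] É. Fouvry and H. Iwaniec, Gaussian primes, *Acta Arith.* **79** (1997), 249–287.

[FI1] J. Friedlander and H. Iwaniec, The polynomial $X^2+Y^4$ captures its primes, *Ann. of Math.* **148** (1998), 945–1040.

[FI2] J. Friedlander and H. Iwaniec, Asymptotic sieve for primes, *Ann. of Math.* **148** (1998), 1041–1065.

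[HB] D. R. Heath-Brown, Primes represented by $x^3+2y^3$, *Acta Math.* **186** (2001), 1–84.

[HL] D. R. Heath-Brown and X. Li, Prime values of $a^2+p^4$, *Invent. Math.* **208** (2017), 441–499.

[Ho] C. Hooley, On the numbers that are representable as the sum of two cubes, *J. Reine Angew. Math.* **314** (1980), 146–173.

[Hu1] M. N. Huxley, The large sieve inequality for algebraic number fields, *Mathematika* **15** (1968), 178–187.

[Hu2] M. N. Huxley, Large values of Dirichlet polynomials, III, *Acta Arith.* **26** (1975), 435–444.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc. Colloq. Publ. **53**, 2004.

[M1] J. Merikoski, The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes, *Proc. London Math. Soc.* **127** (2023).

[M2] J. Merikoski, On Gaussian primes in sparse sets, *Compositio Math.* **161** (2025), 181–243.

[P] K. Pratt, Primes from sums of two squares and missing digits, *Proc. London Math. Soc.* **120** (2020), 770–830.
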